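\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand\Mod{\operatorname{Mod}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\SL{\operatorname{SL}}
\newcommand\HH{\operatorname{H}}
\newcommand\I{\mathcal{I}}
\newcommand\Z{\mathbb{Z}}
\newcommand\BB{\mathbb{B}}
\newcommand\Span[1]{\langle #1 \rangle}
\newcommand\Head[1]{\smallskip\noindent{\bf #1}}

\title{Minimal Generating Sets for the Torelli Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimal number of generators of the Torelli group of every partitioned surface. In genus $g \geq 3$ all of these groups are finitely generated, and each has a generating set of bounding pair maps whose size is the rank of its abelianization. In particular, the Torelli group of a closed surface of genus $g \geq 3$ is generated by $\binom{2g+1}{3}$ bounding pair maps of genus one. This is optimal and answers a question of Johnson. The main step is to generate the kernel of the Birman exact sequence by as few Torelli orbits as possible. In genus at most $2$, we decide which Torelli groups are finitely generated and find their ranks.
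\end{abstract}

\section{Introduction}

Write $\Sigma_{g,n}$ for a compact connected oriented surface of genus $g$ with $n$ boundary components, and $\Sigma_g$ for $\Sigma_{g,0}$. The {\em mapping class group} $\Mod(\Sigma)$ of such a surface $\Sigma$ consists of the isotopy classes of orientation-preserving homeomorphisms that are the identity on $\partial\Sigma$. The {\em Torelli group} $\I(\Sigma_g)$ is the kernel of the action of $\Mod(\Sigma_g)$ on $\HH_1(\Sigma_g;\Z)$.

Putman \cite{P1} extended this definition to surfaces with boundary. A {\em partitioned surface} $(\Sigma,P)$ is a surface with a partition $P$ of its boundary components into {\em blocks}; for a closed surface, $P=\emptyset$. A {\em capping} is a closed surface obtained by gluing one connected surface to each block. The Torelli group $\I(\Sigma,P)$ is the subgroup of $\Mod(\Sigma)$ acting trivially on the homology of a capping, and it does not depend on the capping. Let $V=V(\Sigma,P)$ be the quotient of $\HH_1(\Sigma;\Z)$ obtained by killing the sum of the oriented boundary components in each block. For $\Sigma=\Sigma_{g,n}$, this is a free abelian group of rank
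$$m = 2g+n-|P|.$$
A {\em $P$-bounding pair map} is a product $T_{\gamma}T_{\gamma'}^{-1}$ of Dehn twists about disjoint nonisotopic curves that can be oriented to have the same class in $V$.

The main generation theorem of \cite{P1} says that for $g \geq 1$ the group $\I(\Sigma,P)$ is generated by all $P$-bounding pair maps and all twists about curves that are trivial in $V$. This set is usually infinite, and we ask how many generators are really needed. Let $d(G)$ denote the least size of a generating set for a group $G$. There is an obvious bound $d(G) \geq d(G^{\mathrm{ab}})$, and our main theorem says that it is attained.

\begin{theorem}
\label{thm:main}
Let $(\Sigma_{g,n},P)$ be a partitioned surface with $g \geq 3$, and set $m=2g+n-|P|$. Then
$$d\bigl(\I(\Sigma_{g,n},P)\bigr) = d\bigl(\I(\Sigma_{g,n},P)^{\mathrm{ab}}\bigr) = \binom{m+1}{3} + |P|\,(m+1).$$
Moreover, there is a generating set of this size consisting of $P$-bounding pair maps.
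\end{theorem}

For closed surfaces we can also control the type of the generators. A bounding pair map $T_\gamma T_{\gamma'}^{-1}$ on $\Sigma_g$ has {\em genus one} if $\gamma$ and $\gamma'$ are nonseparating and together bound a copy of $\Sigma_{1,2}$.

\begin{theorem}
\label{thm:closed}
For $g \geq 3$, the group $\I(\Sigma_g)$ is generated by $\binom{2g+1}{3}$ bounding pair maps of genus one.
\end{theorem}

Whether $\binom{2g+1}{3}$ generators suffice was asked by Johnson \cite{J2}; it is Question 5.2 in Margalit's problem list \cite{Ma}.

The restriction on the genus in Theorem \ref{thm:main} is necessary. The remaining cases are as follows. Call $P$ {\em discrete} if all of its blocks are singletons.

\begin{theorem}
\label{thm:low}
Let $\I=\I(\Sigma_{g,n},P)$ with $n \geq 1$ or $g=2$.
\begin{itemize}
\item If $g=1$ and $P$ is discrete, then $d(\I)=d(\I^{\mathrm{ab}})=3n-2$.
\item If $g=0$, one block has size $s \leq 3$, and all other blocks are singletons, then $d(\I)=d(\I^{\mathrm{ab}})=\binom{n}{2}-\binom{s}{2}$.
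\item In every other case with $g \leq 2$, the group $\I^{\mathrm{ab}}$ is not finitely generated.
\end{itemize}
\end{theorem}

\noindent
Since $\I(\Sigma_0)$ and $\I(\Sigma_1)$ are trivial, we obtain the following.

\begin{corollary}
For every partitioned surface, $d(\I(\Sigma,P))=d(\I(\Sigma,P)^{\mathrm{ab}})$.
\end{corollary}

We prove Theorems \ref{thm:main} and \ref{thm:closed} by building up the surface one handle or boundary component at a time. Both steps are governed by the Birman exact sequence for the Torelli group, whose kernel is essentially the commutator subgroup of a free group $\pi=\pi_1(\Sigma)$. This kernel is not finitely generated, but $\I(\Sigma,P)$ acts on it. Our key result, Theorem \ref{thm:key}, says that $[\pi,\pi]$ is generated by the $\I(\Sigma,P)$-orbits of $\binom{m+1}{2}+1$ explicit simple loops. With this count, no step of the induction wastes a generator.

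\Head{History and Comments:}
Birman \cite{Bi} and Powell \cite{Po} found the first generating set for $\I(\Sigma_g)$. Johnson \cite{J2} proved that $\I(\Sigma_g)$ is finitely generated for $g \geq 3$, with a number of generators exponential in $g$, and he showed \cite{J3} that its abelianization has rank $\binom{2g+1}{3}$. For $g=3$ he cut his generating set down to the optimal $35$ elements. This is the base case of our induction, and we do not reprove it. Putman \cite{P2} obtained the first cubic bound, $57\binom{g}{3}$, and Church and Putman \cite{CP} lowered it to $42\binom{g}{3}$, which appears to be the best previous bound. For comparison, $\binom{2g+1}{3}$ is asymptotic to $8\binom{g}{3}$.

Less was known for surfaces with several boundary components. If $P$ is discrete and $g \geq 3$, then finite generation follows from the Birman exact sequence. Stylianakis \cite{S} recently proved finite generation for $\Sigma_{g,2}$ with a single block, with a bound of $103\binom{g}{3}$ generators, and suggested that it holds for any number of boundary components. The abelianization for a single block was computed by van den Berg \cite{vdB}.

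The outline of our induction on the genus is due to Putman. He showed in \cite{P2} that $\I(\Sigma_g)$ is generated by the stabilizers of two curves, and pointed out that good generating sets for these stabilizers would give small generating sets for $\I(\Sigma_g)$. That paper also studies Torelli orbits in $[\pi,\pi]$. Our Theorem \ref{thm:torus} is a version of \cite[Lemma A.1]{P1} with the basepoint on the boundary; the proof given there needs an interior basepoint. Arguments with symplectic summands, related in spirit to Section \ref{sec:planes}, are used for abelian quotients of subgroups of the Torelli group in \cite{BMP}.

\Head{Outline and Conventions:}
Section \ref{sec:prelim} collects preliminaries. In Section \ref{sec:gens} we state Theorem \ref{thm:key} and use it to construct our generating sets, and in Section \ref{sec:lower} we show that they are minimal. Theorem \ref{thm:key} is proved in Section \ref{sec:key} and Theorem \ref{thm:low} in Section \ref{sec:low}. An appendix contains the proof of a lemma on orbits.

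Homology has coefficients in $\Z$ unless others are shown. The intersection pairing is written $x \cdot y$, and $[u,v]=uvu^{-1}v^{-1}$. A sequence $a_1,b_1,\ldots,a_h,b_h$ is {\em symplectic} if $a_i \cdot b_j=\delta_{ij}$ and $a_i \cdot a_j=b_i \cdot b_j=0$. The radical of the pairing on $V$ is denoted $R$. It is spanned by the boundary classes, and $V/R \cong \HH_1(\Sigma_g)$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{The Birman exact sequences}
\label{sec:birman}

Let $S'$ be obtained from a surface $S$ by gluing a disc to a boundary component $c_1$, and assume that $\chi(S')<0$. The kernel of $\Mod(S) \to \Mod(S')$ is the disc-pushing subgroup $\pi_1(US')$, where $US'$ is the unit tangent bundle. It is a central extension of $\pi_1(S')$ by $\Span{T_{c_1}}$. A simple loop $\gamma$ determines two curves $\gamma_1,\gamma_2$ in $S$, one on each side of $\gamma$, which bound a pair of pants together with $c_1$. The {\em push} $T_{\gamma_1}T_{\gamma_2}^{-1}$ along $\gamma$ lies in $\pi_1(US')$ and projects to $\gamma^{\pm1}$.

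\begin{theorem}[{\cite[Theorem 4.1]{P1}}]
\label{thm:birman}
Let $Q$ be a partition of the boundary components of $S$, and let $Q'$ be the induced partition for $S'$. Then $\I(S,Q) \to \I(S',Q')$ is onto. If $\{c_1\} \in Q$, then its kernel is $\pi_1(US')$. Otherwise, its kernel projects isomorphically onto the kernel of $\pi_1(S') \to V(S',Q')$.
\end{theorem}

We will mostly use a split form of this theorem. Let $(\Sigma,P)$ have positive genus, and let $c$ be a boundary component containing a basepoint $\ast$. Set $\pi=\pi_1(\Sigma,\ast)$. Form $\Sigma^+$ by gluing a pair of pants to $c$, and let $c_1,c_2$ be the two new boundary components. Let $P^+$ be obtained from $P$ by replacing $c$ with both $c_1$ and $c_2$. Let $P^\bullet$ be obtained by replacing $c$ with $c_2$ and adding the block $\{c_1\}$. Gluing a disc to $c_1$ gives back $\Sigma$ with a collar attached, so the inclusion $\Sigma \subset \Sigma^+$ splits the sequences of Theorem \ref{thm:birman}:
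\begin{equation}
\label{eq:split}
\I(\Sigma^+,P^\bullet) = \pi_1(U\Sigma) \rtimes \I(\Sigma,P), \qquad \I(\Sigma^+,P^+) = K \rtimes \I(\Sigma,P).
\end{equation}
Here $K \cong \ker(\pi \to V)$, and in both cases the conjugation action of $\I(\Sigma,P)$ projects to its usual action on $\pi$. The inclusion takes $P$-bounding pair maps to bounding pair maps for $P^+$ and for $P^\bullet$.

\subsection{Standard bases}
\label{sec:bases}

Keep the above notation, with $\Sigma=\Sigma_{g,n}$. Fix one of the usual free bases $\alpha_1,\beta_1,\ldots,\alpha_g,\beta_g,\delta_1,\ldots,\delta_{n-1}$ of $\pi$. Thus these are simple loops meeting only at $\ast$, the $\delta_j$ encircle the boundary components other than $c$, and the loop around $c$ is
$$\zeta = t_1 \cdots t_g\, \delta_1 \cdots \delta_{n-1}, \qquad \text{where } t_i=[\alpha_i,\beta_i].$$
The images of this basis under $\Mod(\Sigma)$ are the {\em standard bases}. We fix the sign of the intersection pairing so that the classes $a_i,b_i \in V$ of the loops $\alpha_i,\beta_i$ form a symplectic sequence.

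By the Dehn--Nielsen theorem \cite[\S 5.7]{ZVC}, an automorphism of $\pi$ that fixes $\zeta$ and the conjugacy class of each $\delta_j$ is induced by a mapping class. The following automorphisms, defined for any standard basis, are of this kind. Basis elements that are not mentioned are fixed.
\begin{itemize}
\item The group $\mathcal{H}_i$ of automorphisms of $A_i=\Span{\alpha_i,\beta_i}$ that fix $t_i$. It acts on $\HH_1(A_i)$ through all of $\SL_2(\Z)$. It has elements taking $(\alpha,\beta)=(\alpha_i,\beta_i)$ to each of
\begin{equation}
\label{eq:handle}
(\alpha,\beta\alpha), \quad (\alpha\beta^{-1},\beta), \quad (\beta^{-1},\beta\alpha\beta^{-1}), \quad (\alpha\beta\alpha^{-1},\alpha^{-1}).
\end{equation}
\item The automorphism taking $(\alpha_i,\beta_i,\alpha_{i+1},\beta_{i+1})$ to $(\alpha_{i+1},\beta_{i+1},t_{i+1}^{-1}\alpha_it_{i+1},t_{i+1}^{-1}\beta_it_{i+1})$.
\item The following three twists, each of which fixes the indicated element $s$:
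\begin{align*}
\tau &: \ \beta_1,\alpha_2 \text{ are conjugated by } s, \ \ \alpha_1 \mapsto \alpha_1s^{-1}, \ \ \beta_2 \mapsto \beta_2s^{-1} && (s=\beta_1^{-1}\alpha_2),\\
\nu &: \ \alpha_1,\beta_1,\alpha_2 \text{ are conjugated by } s, \ \ \beta_2 \mapsto \beta_2s^{-1} && (s=t_1\alpha_2),\\
\rho_j &: \ \delta_1,\ldots,\delta_j \text{ are conjugated by } s, \ \ \beta_g \mapsto s\beta_g && (s=\beta_g\alpha_g^{-1}\beta_g^{-1}\delta_1\cdots\delta_j).
\end{align*}
Here conjugation by $s$ is $w \mapsto sws^{-1}$.
\end{itemize}

\begin{definition}
A {\em handle pair} is the pair $(\alpha_1,\beta_1)$ from some standard basis. Its commutator is a {\em torus loop}. A {\em pants pair} is the pair $(\alpha_1,\alpha_2)$ from some standard basis. A {\em plane} is a submodule $\Span{x,y}$ of $V$ with $x \cdot y=1$, and the plane of the torus loop $[\alpha_1,\beta_1]$ is $\Span{a_1,b_1}$.
\end{definition}

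Every $(\alpha_i,\beta_i)$ is a handle pair. By \eqref{eq:handle}, the pants pairs are also exactly the pairs $(\beta_1^{-1},\alpha_2)$ from standard bases. The following lemma is proved in the appendix.

\begin{lemma}
\label{lem:orbits}
Let $(\Sigma,P)$ be as above.
\begin{enumerate}
\item Every symplectic sequence in $V$ is the sequence of classes of an initial segment of a standard basis.
\item Two handle pairs with the same classes in $V$ lie in the same $\I(\Sigma,P)$-orbit. The same holds for pants pairs.
\end{enumerate}
\end{lemma}

\noindent
Using $\mathcal{H}_1$ to change the basis of a plane, we deduce that the torus loops with a given plane form a single $\I(\Sigma,P)$-orbit.

Finally, if $g \geq 2$ and $(\xi,\eta)=(\beta_1^{-1},\alpha_2)$, then $\tau$ fixes both $t_1\xi^{-1}=\alpha_1\beta_1\alpha_1^{-1}$ and $\eta^{-1}t_2=\beta_2\alpha_2^{-1}\beta_2^{-1}$. Since it conjugates $\xi$ and $\eta$ by $\xi\eta$, we get
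\begin{equation}
\label{eq:tau}
\tau(t_1)=t_1\,[\xi,\eta]^{-1}, \qquad \tau(t_2)=[\xi,\eta]\,t_2.
\end{equation}

\subsection{Two results on closed surfaces}

\begin{theorem}[{Johnson \cite{J2}; see also \cite[\S 2.1]{P2}}]
\label{thm:johnson}
The group $\I(\Sigma_3)$ is generated by $35$ bounding pair maps.
\end{theorem}

\noindent
Note that on $\Sigma_3$ every bounding pair of nonseparating curves has genus one.

\begin{theorem}[{Putman \cite{P2}}]
\label{thm:two}
Let $g \geq 3$, and let $\alpha$ and $\beta$ be simple closed curves on $\Sigma_g$ that cross once. Then $\I(\Sigma_g)$ is generated by the stabilizers of $\alpha$ and $\beta$.
\end{theorem}

\noindent
Indeed, consider the graph whose vertices are the oriented curves homologous to $\alpha$ or $\beta$, two being adjacent when they cross once. It is connected by \cite[Lemma 3.1]{P2}. The Torelli group acts on it without inversions, and is transitive on edges by \cite[Lemma A.3]{P1}.

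\section{Generators for the Torelli groups}
\label{sec:gens}

Let $(\Sigma_{g,n},P)$ have $g \geq 3$ and $n \geq 1$. Let $a_i,b_i \in V$ come from a standard basis, and let $r_1,\ldots,r_k$ be a basis for $R$, so $m=2g+k$. Set $h_i=a_{i+1}+b_{i+1}$, with indices read modulo $g$. Let $\mathcal{L}$ be the following list of planes:
\begin{itemize}
\item[(L1)] $\Span{a_i,b_i}$ for $1 \leq i \leq g$;
\item[(L2)] $\Span{a_i,b_i+z}$ and $\Span{a_i+z,b_i}$ for $1 \leq i \leq g$ and $z \in \{h_i\} \cup \{a_j,b_j \mid i<j\leq g\} \cup \{r_1,\ldots,r_k\}$;
\item[(L3)] $\Span{a_1+r_j,b_1+z}$ for $1 \leq j \leq k$ and $z \in \{h_1\} \cup \{r_l \mid j<l\leq k\}$;
\item[(L4)] $\Span{a_1+b_1,b_1+h_1}$.
\end{itemize}
The length of this list is
$$g+(2g^2+2gk)+\binom{k+1}{2}+1=\binom{m+1}{2}+1.$$

\begin{theorem}
\label{thm:key}
With this notation, let $N$ be an $\I(\Sigma,P)$-invariant subgroup of $\pi$. If each plane in $\mathcal{L}$ is the plane of a torus loop in $N$, then $N$ contains $[\pi,\pi]$.
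\end{theorem}

\noindent
The proof occupies Section \ref{sec:key}. In this section we assume the theorem and construct our generating sets.

\subsection{Adding a boundary component}

\begin{lemma}
\label{lem:single}
\leavevmode
\begin{enumerate}
\item For $g \geq 2$, the kernel of $\I(\Sigma_{g,1}) \to \I(\Sigma_g)$ is generated by $2g+1$ pushes along nonseparating simple loops.
\item Let $\Sigma=\Sigma_{g,n}$ with $g,n \geq 1$, and let $P$ be discrete. Then $\I(\Sigma^+,P^\bullet)$ is generated by $\I(\Sigma,P)$ and $2g+1$ further elements. For $g \geq 2$, these can be taken to be $P^\bullet$-bounding pair maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pushes along the $\alpha_i$ and the $\beta_i$, together with $T_{c_1}$. If $g \geq 2$, then $\beta_1^{-1}$, $\alpha_2$ and $\beta_1^{-1}\alpha_2$ are nonseparating simple loops, and the lantern relation writes $T_{c_1}$ as a product of the three corresponding pushes, each with exponent $\pm1$. In that case we may thus replace $T_{c_1}$ by the push along $\beta_1^{-1}\alpha_2$. Pushes are bounding pair maps since $c_1$ is trivial in homology. This proves the first assertion.

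For the second, let $\Gamma$ be generated by $\I(\Sigma,P)$ and these $2g+1$ elements. The image $N$ of $\Gamma \cap \pi_1(U\Sigma)$ in $\pi$ is $\I(\Sigma,P)$-invariant and contains all $\alpha_i$ and $\beta_i$. By \eqref{eq:split} it is enough to show that $N=\pi$. Applying $\rho_j$ to the handle pair $(\alpha_g,\beta_g\alpha_g)$ gives the handle pair
$$(\alpha_g,\ \beta_g\alpha_g^{-1}\beta_g^{-1}\,\delta_1\cdots\delta_j\,\beta_g\alpha_g).$$
Since $P$ is discrete, its classes in $V$ are $(a_g,b_g)$. By Lemma \ref{lem:orbits}, its second entry is in the orbit of $\beta_g$ and so lies in $N$. Hence $\delta_1\cdots\delta_j \in N$ for all $j$, and $N=\pi$.
\end{proof}

\begin{lemma}
\label{lem:block}
Let $(\Sigma,P)$ have $g \geq 3$ and $n \geq 1$. Then $\I(\Sigma^+,P^+)$ is generated by $\I(\Sigma,P)$ and $\binom{m+1}{2}+|P|$ further $P^+$-bounding pair maps. If $n=1$, then we can take one of these to be $T_{c_1}T_{c_2}^{-1}$ and all the others to have the form $T_{c_1}T_\gamma^{-1}$, where $c_1 \cup \gamma$ bounds a copy of $\Sigma_{1,2}$.
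\end{lemma}

\begin{proof}
Let $\theta \in \pi$ be a simple separating loop that is trivial in $V$. Let $\theta_1 \subset \Sigma$ be the boundary curve of the subsurface that $\theta$ cuts off, and let $\theta_2$ be the other curve in the push along $\theta$. Then $T_{\theta_1} \in \I(\Sigma,P)$, and $f_\theta=T_{c_1}T_{\theta_2}^{-1}$ is a $P^+$-bounding pair map. The product $T_{\theta_1}f_\theta$ lies in both the Torelli group and the disc-pushing subgroup, so it is the element of $K$ corresponding to $\theta^{\pm1}$ (compare \cite[Lemma 4.2]{P1}). By \eqref{eq:split}, if the $\I(\Sigma,P)$-orbits of a set of such loops $\theta$ generate $\ker(\pi \to V)$, then $\I(\Sigma,P)$ and the $f_\theta$ generate $\I(\Sigma^+,P^+)$.

Take one torus loop for each plane in $\mathcal{L}$. For each of the $|P|-1$ blocks not containing $c$, take also a simple loop cutting off a planar subsurface that contains exactly the boundary components in that block. The orbits of the torus loops generate $[\pi,\pi]$ by Theorem \ref{thm:key}, and the other loops generate $\ker(\pi \to V)$ modulo $[\pi,\pi]$. This gives the required number of elements.

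If $n=1$, then $\zeta=t_1\cdots t_g$. Since the orbits of $t_2,\ldots,t_g$ are provided by (L1), we may use $\zeta$ in place of the loop for $\Span{a_1,b_1}$. We have $f_\zeta=T_{c_1}T_{c_2}^{-1}$, and for a torus loop $\theta$ the curves $c_1$ and $\theta_2$ bound a copy of $\Sigma_{1,2}$.
\end{proof}

\subsection{Adding a handle}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
We induct on the genus, starting with Theorem \ref{thm:johnson}. Assume the result for some $g \geq 3$. Choose curves $\alpha,\beta$ on $\Sigma_{g+1}$ that cross once, and let $\Sigma \cong \Sigma_{g,1}$ be the complement of an open regular neighborhood of $\alpha \cup \beta$.

Lift each of the $\binom{2g+1}{3}$ generators of $\I(\Sigma_g)$ to $\Sigma$ by isotoping its genus one subsurface off the deleted disc. These lifts and the $2g+1$ pushes from Lemma \ref{lem:single} generate the Torelli group $\I(\Sigma)$. All of them have genus one in $\Sigma_{g+1}$. For a push, this is because its two curves bound the union of a pair of pants and the neighborhood of $\alpha \cup \beta$.

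Cutting $\Sigma_{g+1}$ along $\alpha$ gives $\Sigma^+$, and the stabilizer of $\alpha$ in $\I(\Sigma_{g+1})$ is the image of $\I(\Sigma^+,\{\{c_1,c_2\}\})$; see \cite[\S 5]{P1}. The element $T_{c_1}T_{c_2}^{-1}$ maps to the identity. By Lemma \ref{lem:block}, the stabilizer is therefore generated by $\I(\Sigma)$ and $\binom{2g+1}{2}$ bounding pair maps of genus one. The same is true for $\beta$, with the same subgroup $\I(\Sigma)$. By Theorem \ref{thm:two}, the group $\I(\Sigma_{g+1})$ is generated by
$$\binom{2g+1}{3}+(2g+1)+2\binom{2g+1}{2}=\binom{2g+3}{3}$$
bounding pair maps of genus one.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Set $D(m,p)=\binom{m+1}{3}+p(m+1)$. Theorem \ref{thm:closed} gives $D(2g,0)$ generators for $\I(\Sigma_g)$. Applying Lemma \ref{lem:single} a total of $|P|$ times, we get $D(2g,|P|)$ bounding pair maps generating the Torelli group of $\Sigma_{g,|P|}$ with the discrete partition. Now enlarge the blocks, one boundary component at a time, until we reach $(\Sigma_{g,n},P)$. Each step raises $m$ by one, and by Lemma \ref{lem:block} it adds
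$$\binom{m+1}{2}+|P|=D(m+1,|P|)-D(m,|P|)$$
bounding pair maps to the generating set.
\end{proof}

\section{The lower bound}
\label{sec:lower}

To finish the proof of Theorem \ref{thm:main}, it is enough to prove the following.

\begin{lemma}
For $g \geq 3$, the dimension of $\HH_1(\I(\Sigma_{g,n},P);\Z/2)$ is at least $\binom{m+1}{3}+|P|(m+1)$.
\end{lemma}

We will use the Birman--Craggs--Johnson homomorphism \cite{J1}. Let $G \geq 3$ and $X=\HH_1(\Sigma_{G,1};\Z/2)$. Let $\BB(X)$ be the commutative $\Z/2$-algebra generated by symbols $\bar x$ for $x \in X$, subject to $\bar x^2=\bar x$ and $\overline{x+y}=\bar x+\bar y+x \cdot y$. The square-free monomials in any basis of $X$ form a basis of $\BB(X)$. For a subspace $Y \subset X$, let $\BB_d(Y)$ be the span of the products of at most $d$ symbols from $Y$. Johnson constructed a surjective homomorphism $\sigma \colon \I(\Sigma_{G,1}) \to \BB_3(X)$ satisfying
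\begin{equation}
\label{eq:bcj}
\sigma(T_\gamma T_{\gamma'}^{-1})=\Bigl(\sum_i \bar x_i\bar y_i\Bigr)(\bar z+1).
\end{equation}
Here $\gamma$ and $\gamma'$ are nonseparating curves in the class $z$ that together bound a subsurface, and $x_1,y_1,x_2,y_2,\ldots$ is a maximal symplectic sequence in the homology of that subsurface. Since such maps generate in genus at least $3$, the map $\sigma$ takes the Torelli group of a subsurface $S \cong \Sigma_{g,1}$ with $g \geq 3$ onto $\BB_3(\HH_1(S;\Z/2))$.

\begin{proof}
The case $n=0$ follows from the case $n=1$ and the first part of Lemma \ref{lem:single}, so assume that $n \geq 1$. Fix a block $p_0$. Cap $p_0$ by a planar surface with one extra boundary component, and cap each other block $p$ by a surface of genus one. This embeds $\Sigma=\Sigma_{g,n}$ in some $\Sigma_{G,1}$, and $\I(\Sigma,P)$ maps to $\I(\Sigma_{G,1})$. Let $J$ be the image of $\I(\Sigma,P)$ under $\sigma$. We have an orthogonal decomposition
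$$X=X_0 \oplus \bigoplus_{p \neq p_0}\Span{e_p,f_p},$$
where $e_p,f_p$ come from the handle in the cap of $p$. The subspace $X_0$ contains $Y=V/2V$.

We first show that $\BB_3(Y) \subset J$. By Lemma \ref{lem:orbits}, every symplectic sequence of length $2g$ in $V$ is carried by a copy of $\Sigma_{g,1}$ in $\Sigma$. Hence $J$ contains all monomials of degree at most $3$ in such a sequence. Consider a square-free monomial $\mu\,\bar r_{j_1}\cdots\bar r_{j_l}$ of degree at most $3$, where $\mu$ involves only the $\bar a_i$ and $\bar b_i$. Choose distinct vectors $u_1,\ldots,u_l$ among the $a_i$ and $b_i$ that do not occur in $\mu$. Replacing each $u_i$ by $u_i+r_{j_i}$ gives another symplectic sequence, so $J$ contains $\mu\prod_i(\bar u_i+\bar r_{j_i})$. By induction on $l$, it contains our monomial.

For $p \neq p_0$, let $\kappa_p \colon \BB(X) \to \BB(X_0)$ extract the coefficient of $\bar e_p\bar f_p$. Each $\kappa_p$ vanishes on $\BB_3(Y)$. Let $\gamma$ be a nonseparating curve in $\Sigma$ with class $z$. Let $\gamma'$ be the band sum of $\gamma$ with a disjoint curve that cuts off a planar subsurface containing exactly the boundary components in $p$. By \eqref{eq:bcj},
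$$\sigma(T_\gamma T_{\gamma'}^{-1})=(\bar e_p\bar f_p+q)(\bar z+1) \quad \text{for some } q \in \BB(X_0).$$
Thus $\kappa_p$ takes this element to $\bar z+1$, and the other $\kappa_{p'}$ kill it. The elements $\bar z+1$ span $\BB_1(Y)$: the values for $z=a_1,a_2,a_1+a_2$ add up to $1$, and $z$ can also be any of $a_i$, $b_i$, $a_1+r_j$. We conclude that
$$\dim J \geq \dim\BB_3(Y)+(|P|-1)\dim\BB_1(Y)=\binom{m+1}{3}+|P|(m+1). \qedhere$$
\end{proof}

\section{Torelli orbits in the commutator subgroup}
\label{sec:key}

We now prove Theorem \ref{thm:key}. In Section \ref{sec:relation} we translate \eqref{eq:tau} into a rule about planes. In Section \ref{sec:planes} we use this rule to show that $N$ contains every torus loop. In Section \ref{sec:torus} we show that the torus loops generate $[\pi,\pi]$. Until the end of Section \ref{sec:planes}, the notation is that of Theorem \ref{thm:key}.

\subsection{A relation between torus loops}
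\label{sec:relation}

Call $x \in V$ {\em unimodular} if $x \cdot y=1$ for some $y \in V$. An {\em isotropic pair} is a pair $\{x,z\}$ with $x \cdot z=0$ whose image in $V/R$ is a basis for a summand of rank $2$. A triple $(x,y,z)$ is {\em admissible} if $x \cdot y=1$ and $z$ is a unimodular vector orthogonal to $x$ and $y$. In that case $\{x,z\}$ is an isotropic pair, and every isotropic pair arises in this way.

For an isotropic pair $\{x,z\}$, Lemma \ref{lem:orbits} shows that the commutators $[\xi,\eta]$ of the pants pairs $(\xi,\eta)$ with classes $(x,z)$ form a single $\I(\Sigma,P)$-orbit. Denote it by $C(x,z)$.

\begin{definition}
A plane is {\em good} if its torus loops lie in $N$. An isotropic pair $\{x,z\}$ is {\em good} if all eight orbits $C(\pm x,\pm z)$ and $C(\pm z,\pm x)$ lie in $N$.
\end{definition}

\noindent
An orbit that meets $N$ is contained in $N$, so the planes in $\mathcal{L}$ are good.

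\begin{lemma}
\label{lem:rule}
Let $(x,y,z)$ be admissible. If two of $\Span{x,y}$, $\Span{x,y+z}$ and $\{x,z\}$ are good, then so is the third.
\end{lemma}

\begin{proof}
Say that an orbit {\em links} two planes if, whenever $N$ contains two of the three associated orbits, it contains the third.

Choose a standard basis with $(a_1,b_1,a_2)=(y,-x,z)$. Then $t_1$ and $\tau(t_1)$ have planes $\Span{x,y}$ and $\Span{x,y-z}$, and $[\beta_1^{-1},\alpha_2] \in C(x,z)$. By \eqref{eq:tau}, the orbit $C(x,z)$ links these two planes. Next choose a standard basis with $(a_2,b_2,b_1)=(x,y,-z)$. Now $t_2$ and $\tau(t_2)$ have these same two planes, and $[\beta_1^{-1},\alpha_2] \in C(z,x)$. Hence $C(z,x)$ also links $\Span{x,y}$ and $\Span{x,y-z}$.

Apply these two conclusions to the admissible triples
$$(x,y+z,z), \quad (x,y,-z), \quad (-x,-y,z), \quad (-x,-y-z,-z).$$
We find that each of the eight orbits links $\Span{x,y}$ and $\Span{x,y+z}$, and the lemma follows.
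\end{proof}

\subsection{Every plane is good}
\label{sec:planes}

\begin{definition}
A unimodular vector $x$ is {\em full} if every plane containing $x$ is good. For $x \cdot y=1$, set
$$A(x,y)=\{w \in \Span{x,y}^\perp \mid \Span{x,y+w} \text{ is good}\}.$$
\end{definition}

\noindent
Thus $x$ is full exactly when $A(x,y)=\Span{x,y}^\perp$. By Lemma \ref{lem:rule}, an isotropic pair containing a full vector is good. A second application of that lemma gives:
\begin{equation}
\label{eq:fullz}
\text{if $(x,y,z)$ is admissible, $\Span{x,y}$ is good and $z$ is full, then $\pm z \in A(x,y)$.}
\end{equation}

\begin{lemma}
\label{lem:subgroup}
If $A(x,y)$ contains $0$, $e$, $f$ and $e+f$ for some $e,f$ with $e \cdot f=1$, then $A(x,y)$ is a subgroup.
\end{lemma}

\begin{proof}
Write $A=A(x,y)$ and $W=\Span{x,y}^\perp$. Let $z \in W$ be unimodular and $w \in W$. The triple $(x,\,y+w,\,z+(w \cdot z)x)$ is admissible, and its two planes in Lemma \ref{lem:rule} are $\Span{x,y+w}$ and $\Span{x,y+w+z}$. Its isotropic pair depends on $w$ only through $w \cdot z$. We deduce the following.
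\begin{itemize}
\item[$(\ast)$] If $w,w+z \in A$ and $w' \in W$ has $w' \cdot z=w \cdot z$, then $w' \in A$ if and only if $w'+z \in A$.
\end{itemize}
Taking $z=e$, with $w=0$ and with $w=f$, we see that $A$ contains $\Z e$ and $f+\Z e$. Next take $z=f$ and $w \in \Z e$. Then $w \cdot z$ takes every integer value, so $A+f=A$. In particular $\Z e+\Z f \subset A$, and taking $z=e$ and $w \in \Z f$ gives $A+e=A$.

Now let $v \in A$ be arbitrary, and set $z=v+(1-v \cdot f)e$. Then $z \cdot f=1$ and $z+\Z f \subset A$. Applying $(\ast)$ with $w \in \Z f$ gives $A+z=A$, and hence $A+v=A$. So $A$ is a subgroup.
\end{proof}

\begin{lemma}
\label{lem:sum}
If $\{x,x'\}$ is an isotropic pair of full vectors, then $x+x'$ and $x-x'$ are full.
\end{lemma}

\begin{proof}
Since $-x'$ is full, it is enough to treat $x+x'$. Suppose that $x \cdot u=1$ and $x' \cdot u=0$. The triple $(u,-x,-x')$ is admissible, so \eqref{eq:fullz} shows that $\Span{x+x',u}$ is good. By symmetry, the same holds if $x \cdot u=0$ and $x' \cdot u=1$.

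Since $g \geq 3$, there is a symplectic sequence $x,y,x',y',e,f$. By the previous paragraph, $A(x+x',y)$ contains $y'-y$ and every $w \in \Span{x+x',y}^\perp$ with $x \cdot w=0$. Among the latter are $0,e,f,e+f$, so $A(x+x',y)$ is a subgroup. As $x \cdot (y'-y)=-1$, it is all of $\Span{x+x',y}^\perp$.
\end{proof}

Let $H=\Span{a_1,b_1,\ldots,a_g,b_g}$, so $V=H \oplus R$. Since $x'+r=(x+r)+(x'-x)$, two applications of Lemma \ref{lem:sum} give the following for $r \in R$:
\begin{equation}
\label{eq:shift}
\text{if $\{x,x'\}$ is an isotropic pair of full vectors and $x+r$ is full, then $x'+r$ is full.}
\end{equation}

\begin{lemma}
\label{lem:seed}
The vectors $a_i$, $b_i$, $a_1+r_j$ and $a_1+b_1$ are full.
\end{lemma}

\begin{proof}
We treat them in this order.

Assume that $a_j$ and $b_j$ are full for $j<i$. The set $A(a_i,b_i)$ contains $0$ by (L1). It contains $h_i$, all $r_l$, and the $a_j,b_j$ with $j>i$ by (L2). It contains the $a_j,b_j$ with $j<i$ by \eqref{eq:fullz}. By Lemma \ref{lem:subgroup} with $(e,f)=(a_{i+1},b_{i+1})$, it is a subgroup. It contains a basis for $\Span{a_i,b_i}^\perp$, so $a_i$ is full. The set $A(b_i,-a_i)$ contains the negatives of the same vectors, so $b_i$ is full as well.

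Next let $x=a_1+r_j$, and assume that $a_1+r_l$ is full for $l<j$. Set $A=A(x,b_1)$. This is a subset of the span of $R$ and the $a_i,b_i$ with $i \geq 2$. It contains $0$ since $b_1$ is full, the $a_i,b_i$ with $i \geq 2$ by \eqref{eq:fullz}, and $h_1$ by (L3). Hence $A$ is a subgroup, and it remains to show that it contains each $r_l$.
\begin{itemize}
\item For $l>j$, this is given by (L3).
\item For $l<j$, the vector $a_2+r_l$ is full by \eqref{eq:shift}, so it lies in $A$ by \eqref{eq:fullz}. Hence $r_l \in A$.
\item For $l=j$, note that $a_1+a_2$ is full, that $(x,b_1-b_2,a_1+a_2)$ is admissible, and that $\Span{x,b_1-b_2}$ is good. By \eqref{eq:fullz}, the plane
$$\Span{x,b_1-b_2+a_1+a_2}=\Span{x,b_1-b_2+a_2-r_j}$$
is good. Thus $a_2-b_2-r_j \in A$, and so $r_j \in A$.
\end{itemize}

Finally, $A(a_1+b_1,b_1)$ contains $0$ since $b_1$ is full. By \eqref{eq:shift} and \eqref{eq:fullz}, it contains all $a_2+r_l$ and the $a_i,b_i$ with $i \geq 2$. It contains $h_1$ by (L4). It is therefore a subgroup containing a basis, and $a_1+b_1$ is full.
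\end{proof}

\begin{lemma}
\label{lem:allgood}
Every unimodular vector is full. Consequently, $N$ contains every torus loop.
\end{lemma}

\begin{proof}
The unimodular vectors are the sums $x+r$ with $x \in H$ primitive and $r \in R$. We reach all of them in three steps.

\Head{Claim 1:} Every primitive vector in $\Span{a_i,b_i}$ is full.

Suppose that $u,u',v,v'$ is a symplectic sequence of full vectors and that $u+u'$ is full. By Lemma \ref{lem:sum}, the vectors $u+v$ and $u'-v'$ are full. They form an isotropic pair, so $u+u'+v-v'$ is full. This vector forms an isotropic pair with $u+u'$, so $v-v'$ is full. Replacing $(v,v')$ by $(v',-v)$ shows that $v+v'$ is full too.

Apply this with $(u,u')=(a_1,b_1)$. For $i \geq 2$, we see that the set of symplectic bases of $\Span{a_i,b_i}$ consisting of full vectors is closed under elementary operations. It therefore contains all symplectic bases. In particular $a_2+b_2$ is full, and taking $(u,u')=(a_2,b_2)$ settles the case $i=1$.

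\Head{Claim 2:} Every primitive vector $x \in H$ is full.

There are primitive vectors $u_i \in \Span{a_i,b_i}$ such that $x$ lies in $L=\Span{u_1,\ldots,u_g}$. The $u_i$ are full by Claim 1. By Lemma \ref{lem:sum}, elementary operations take a basis of $L$ consisting of full vectors to another such basis. A sequence of these operations produces a basis containing $x$.

\Head{Claim 3:} The vector $x+r$ is full for all primitive $x \in H$ and all $r \in R$.

With $L$ as above, choose a rank $2$ summand of $L$ containing $u_2$ and $x$, and let $x'$ be a basis vector of a complement; here we use $g \geq 3$. Consecutive terms of the sequence $a_1,u_2,x',x$ form isotropic pairs of full vectors. By \eqref{eq:shift}, whether $x+r$ is full therefore depends only on $r$. Let $R_0$ be the set of $r$ for which it is. If $r,r' \in R_0$, then $(a_1+r)-(a_2+r')$ is full by Lemma \ref{lem:sum}, so $r-r' \in R_0$. Thus $R_0$ is a subgroup. It contains each $r_j$ by Lemma \ref{lem:seed}, so $R_0=R$.
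\end{proof}

\subsection{Torus loops generate the commutator subgroup}
\label{sec:torus}

Theorem \ref{thm:key} follows from Lemma \ref{lem:allgood} and the next result.

\begin{theorem}
\label{thm:torus}
If $g \geq 2$ and $n \geq 1$, then the torus loops generate $[\pi,\pi]$.
\end{theorem}

A {\em handle} in a surface $S$ with a basepoint $\ast \in \partial S$ is a one-holed torus $T \subset S$ that meets $\partial S$ in an interval around $\ast$. The group $\Mod(S)$ is transitive on handles, and each $A_i$ is the fundamental group of a handle. We will prove two lemmas that together give the theorem.

\begin{lemma}
\label{lem:onehandle}
Assume that $g \geq 2$, and let $M$ be the subgroup of $\pi$ generated by the torus loops. Then $M$ contains $[A_1,A_1]$.
\end{lemma}

\begin{proof}
Note that $M$ is $\Mod(\Sigma)$-invariant.

\Head{Claim 1:} If $(\xi,\eta)$ is a pants pair, then $M$ contains the commutator subgroup of $Y=\Span{\xi,\eta}$.

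Choose a standard basis with $(\xi,\eta)=(\beta_1^{-1},\alpha_2)$. By \eqref{eq:tau} we have $[\xi,\eta] \in M$, so it is enough to show that $M \cap Y$ is normal in $Y$. It is normalized by $\xi\eta$, since $\tau$ acts on $Y$ as conjugation by $\xi\eta$. Let $E=\Span{\alpha_1,\beta_1,\alpha_2}$. The twist $\nu$ acts on $E$ as conjugation by $t_1\eta$, so this element normalizes $M \cap E$. So does $t_1$, which lies in $M \cap E$. Hence $\eta$ normalizes $M \cap E$, and therefore also $M \cap Y$.

\Head{Claim 2:} If $(\gamma,\gamma')$ is a handle pair and $t=[\gamma,\gamma']$, then $\gamma^kt\gamma^{-k} \in M$ for all $k \in \Z$.

By \eqref{eq:handle}, there is a standard basis with $t_1=t$ and $\gamma=\alpha_1\beta_1\alpha_1^{-1}$. Set $y=\alpha_2\beta_2^{-1}$. Again by \eqref{eq:handle}, both $(\gamma,y)$ and $(\gamma,\beta_2^{-1})$ are pants pairs. The twist $\tau$ takes the second one to the pants pair $(\gamma,\beta_1^{-1}y)$, and the subgroup generated by this pair contains $\gamma\beta_1^{-1}y=ty$. By Claim 1, both $[\gamma^k,y]$ and $[\gamma^k,ty]$ lie in $M$. The claim now follows from the identity
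$$[\gamma^k,ty]=(\gamma^kt\gamma^{-k})\,[\gamma^k,y]\,t^{-1}.$$

To finish, let $T$ be the handle with fundamental group $A_1$. Every nonseparating simple loop $\gamma$ in $T$ can be oriented to be the first entry of a handle pair with commutator $t_1$. By Claim 2, it is enough to show that the elements $\gamma^kt_1\gamma^{-k}$ generate $[A_1,A_1]$.

Let $\widetilde T$ be the plane with each point of $\Z^2$ blown up to its circle of directions. Identify $T$ with $\widetilde T/\Z^2$, placing $\ast$ at an irrational direction, and lift $\ast$ to the circle over $0$. Then $\pi_1(\widetilde T)=[A_1,A_1]$. For a primitive vector $v \in \Z^2$, the segment $[0,v]$ projects to a nonseparating embedded arc. Sliding its ends along $\partial T$ to $\ast$ gives a simple loop $\gamma_v$. For $k \geq 0$, the lift of $\gamma_v^k$ stays in the blow-up of the segment $[0,kv]$ and ends on the circle over $kv$.

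Let $D$ be a round disc about $0$ with no lattice point on its boundary. The segments from $0$ to the lattice points of $D$ form a tree containing all of these points, so the blow-up of $D$ deformation retracts to the blow-up of the tree. The fundamental group of the latter is generated by the loops $\gamma_v^kt_1\gamma_v^{-k}$ with $k \geq 0$ and $kv \in D$. Since such discs exhaust the plane, we are done.
\end{proof}

\begin{lemma}
Let $S$ be a surface of positive genus with a basepoint on its boundary. Let $M$ be a $\Mod(S)$-invariant subgroup of $\pi_1(S)$ that contains the commutator subgroup of the fundamental group of a handle. Then $M$ contains the commutator subgroup of $\pi_1(S)$.
\end{lemma}

\begin{proof}
We induct on the rank of $\pi_1(S)$, the case $S=\Sigma_{1,1}$ being trivial. Fix a standard basis. Suppose that $F$ is generated by a proper subset of it that includes both $\alpha_i$ and $\beta_i$ for some $i$. Then $F$ is the fundamental group of a subsurface of positive genus, namely a regular neighborhood of the generating loops. By induction $[F,F] \subset M$. The same then holds for the images of $F$ under $\Mod(S)$. Note that $F$ is a free factor, so $\HH_1(F)$ injects into $\HH_1(S)$.

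\Head{Case 1:} The genus of $S$ is at least $2$.

For $i=1,2$, let $F_i$ be generated by all basis elements except $\beta_i$. Given $h \in \HH_1(S)$, say that $F$ is an {\em $(i,h)$-subgroup} if $F=\phi(F_i)$ for some $\phi \in \mathcal{H}_i$ and $h \in \HH_1(F)$. These exist for every $h$, since $\SL_2(\Z)$ is transitive on primitive vectors. As $[F,F] \subset M$, the elements of $F$ in the class $h$ lie in a single coset $Mw$.

Let $\phi_1(F_1)$ be a $(1,h)$-subgroup and $\phi_2(F_2)$ a $(2,h)$-subgroup. Both contain the group generated by $\phi_1(\alpha_1)$, $\phi_2(\alpha_2)$ and the basis elements outside $A_1$ and $A_2$. This group has an element in the class $h$, so the two cosets agree. It follows that the coset depends only on $h$; call it $M_h$.

Let $x$ be a basis element or the inverse of one, and choose $i \in \{1,2\}$ with $x \notin A_i$. Any $(i,h)$-subgroup contains $x$ and is also an $(i,h+[x])$-subgroup, so $M_hx=M_{h+[x]}$. Since $M_0=M$, we get $Mw=M_{[w]}$ for all $w \in \pi_1(S)$. In particular, $w \in M$ when $[w]=0$.

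\Head{Case 2:} The genus of $S$ is $1$, and $S$ has $n \geq 2$ boundary components.

Write $\zeta=[\alpha,\beta]\delta_1\epsilon$ with $\epsilon=\delta_2\cdots\delta_{n-1}$. Set
$$F=\Span{\alpha,\beta,\delta_2,\ldots,\delta_{n-1}} \quad \text{and} \quad F_0=\Span{\alpha,\delta_2,\ldots,\delta_{n-1}}.$$
Then $\pi_1(S)=F \ast \Span{\zeta}$. The twist about the boundary component containing the basepoint acts as conjugation by $\zeta^{\pm1}$, so $\zeta$ normalizes $M$.

The group $\rho_1(F)$ contains $F_0$ and $\alpha\rho_1(\beta)=\zeta y$, where $y=\epsilon^{-1}\beta \in F$. For $w \in F_0$, both $[w,y]$ and $[w,\zeta y]$ thus lie in $M$. Since
$$[w,\zeta y]=[w,\zeta]\;\zeta[w,y]\zeta^{-1},$$
we get $[w,\zeta] \in M$. Applying $\mathcal{H}_1$, the same holds for $w \in \phi(F_0)$ with $\phi \in \mathcal{H}_1$. Every element of $F$ can be written as $vw$ with $w$ of this kind and $v \in [F,F] \subset M$, and $[vw,\zeta]=v\,[w,\zeta]\,\zeta v^{-1}\zeta^{-1}$. Hence $[w,\zeta] \in M$ for all $w \in F$.

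It follows that $M\zeta^kw\zeta=M\zeta^{k+1}w$ for all $k \in \Z$ and $w \in F$. The set of cosets $M\zeta^kw$ is therefore closed under right multiplication by $F$ and by $\zeta^{\pm1}$. More precisely, every $u \in \pi_1(S)$ satisfies $Mu=M\zeta^kw$ for some $k \in \Z$ and $w \in F$ with $[u]=k[\zeta]+[w]$. If $[u]=0$, then $k=0$ and $w \in [F,F]$, so $u \in M$.
\end{proof}

\section{Genus at most two}
\label{sec:low}

\begin{proof}[Proof of Theorem \ref{thm:low}]
We will use repeatedly that gluing discs to boundary components induces surjections of Torelli groups (Theorem \ref{thm:birman}).

\Head{Genus 2.} The group $\I$ surjects onto $\I(\Sigma_2)$, which is free of infinite rank by a theorem of Mess \cite{Me}.

\Head{Genus 1.} The group $\I(\Sigma_{1,1})$ is infinite cyclic, generated by the boundary twist. If $P$ is not discrete, then $\I$ surjects onto $\I(\Sigma_{1,2},\{\{c_1,c_2\}\})$. By \eqref{eq:split} this group is $[\pi,\pi] \rtimes \Z$, where $\pi$ is free of rank $2$. The generator of $\Z$ acts as conjugation by $\zeta^{\pm1} \in [\pi,\pi]$, so the group is isomorphic to $[\pi,\pi] \times \Z$. Its abelianization has infinite rank.

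If $P$ is discrete, then $d(\I) \leq 3n-2$ by Lemma \ref{lem:single}. For the lower bound, consider the surjection $\pi_1(U\Sigma) \to \HH_1(U\Sigma_1) \cong \Z^3$ given by filling in all boundary components. It is invariant under $\I(\Sigma,P)$, whose elements become isotopic to the identity on $\Sigma_1$. By \eqref{eq:split}, each new boundary component raises the torsion-free rank of the abelianization by at least $3$.

\Head{Genus 0.} Regard $\Sigma_{0,n}$ as a disc with $n-1$ holes. Its mapping class group is the product of $\Z^{n-1}$ and the pure braid group on $n-1$ strands. It is generated by the twists about the holes and one twist for each pair of holes, and these $\binom{n}{2}$ twists give a basis for its abelianization. This settles the case $s=1$, where $\I=\Mod(\Sigma_{0,n})$.

Suppose that $s$ is $2$ or $3$. Filling in the singleton blocks gives a map $\Mod(\Sigma_{0,n}) \to \Mod(\Sigma_{0,s}) \cong \Z^{\binom{s}{2}}$. The target acts faithfully on the homology of a capping of $\Sigma_{0,s}$ by one connected surface, so the kernel is $\I$. If $n=s$, then $\I$ is trivial, as claimed. Otherwise, take the outer boundary to be a singleton block. Then $\binom{s}{2}$ of the twists about holes generate a central subgroup $Z$ that maps isomorphically to $\Mod(\Sigma_{0,s})$. Hence $\I \cong \Mod(\Sigma_{0,n})/Z$, and both this group and its abelianization need exactly $\binom{n}{2}-\binom{s}{2}$ generators.

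In the remaining cases, $\I$ surjects onto $\I(\Sigma_{0,4},Q)$, where $Q$ is $Q_1=\{\{1,2\},\{3,4\}\}$ or $Q_2=\{\{1,2,3,4\}\}$. The quotient $F$ of $\Mod(\Sigma_{0,4})$ by its boundary twists is free of rank $2$. Let $J$ be the image of $\I(\Sigma_{0,4},Q)$ in $F$. Any two curves in $\Sigma_{0,4}$ have algebraic intersection number $0$, so their twists act on the homology of a capping by commuting transvections. Thus $J \supset [F,F]$. In a capping for $Q_1$, let $x^\ast$ be the class of a curve that crosses boundary components $1$ and $2$ once each and misses the others. Define $z^\ast$ in the same way for $3$ and $4$. The homomorphism $f \mapsto (f(x^\ast)-x^\ast) \cdot z^\ast$ vanishes on the boundary twists and on $\I(\Sigma_{0,4},Q_1)$, which contains $\I(\Sigma_{0,4},Q_2)$ by \cite[Theorem 3.6]{P1}. It takes the value $\pm1$ on the twist about a curve separating $\{1,3\}$ from $\{2,4\}$. So $J$ is a nontrivial normal subgroup of infinite index in $F$, and is therefore free of infinite rank.
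\end{proof}

\appendix
\section{Appendix on orbits of loops}

We prove Lemma \ref{lem:orbits}. For a partitioned surface $(\Sigma,P)$ of any genus, let $\widehat\Sigma$ be the capping by planar surfaces, and set $\Lambda=\HH_1(\widehat\Sigma)$. Choose all but one boundary component from each block. These curves do not separate $\widehat\Sigma$, and their classes $r_1,\ldots,r_k$ form a basis for $R$. The $a_i$, $b_i$ and $r_j$ thus extend to a symplectic basis for $\Lambda$, and $V$ is identified with $R^\perp \subset \Lambda$. The group $\I(\Sigma,P)$ is the kernel of the action of $\Mod(\Sigma)$ on $\Lambda$.

\begin{lemma}
\label{lem:image}
The image of $\Mod(\Sigma)$ in $\Sp(\Lambda)$ is the group $\Sp(\Lambda)_R$ of isometries fixing $R$ pointwise.
\end{lemma}

\begin{proof}
The image certainly lies in $\Sp(\Lambda)_R$. This group preserves $V$, and already the mapping classes supported on a copy of $\Sigma_{g,1}$ induce all of $\Sp(V/R)$. An element acting trivially on $V/R$ acts on $V$ by $v \mapsto v+\psi(v)$ for some $\psi \in \operatorname{Hom}(V/R,R)$. For $u$ one of the $a_i$ or $b_i$, the class $u+r_j$ is represented by a simple closed curve in $\Sigma$. The twist about this curve, composed with the inverse of the twist about a curve in the class $u$, gives $\psi(v)=\pm(v \cdot u)r_j$. These maps generate $\operatorname{Hom}(V/R,R)$.

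Finally, an isometry that is trivial on $V$ has the form $\lambda \mapsto \lambda+\sum_{i,j} s_{ij}(\lambda \cdot r_i)r_j$ for a symmetric integer matrix $(s_{ij})$. The group of these is generated by the transvections along the $r_i$ and the $r_i+r_j$ with $i \neq j$. Each of these classes is represented by a simple closed curve in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:orbits}]
A symplectic sequence in $V$ extends to one of length $2g$. The orthogonal complement in $\Lambda$ of such a sequence is a symplectic lattice of rank $2k$ containing $R$ as a Lagrangian summand. Hence $\Sp(\Lambda)_R$ is transitive on these sequences, and the first assertion follows from Lemma \ref{lem:image}.

For the second, let $f \in \Mod(\Sigma)$ take the first pair of loops to the second. Then $f$ fixes $R$ and the classes $x,y$ of the two loops. Let $\Sigma^\circ$ be the complement of an open regular neighborhood of the union of $c$ and the first pair. It is connected. We claim that some $f^\circ \in \Mod(\Sigma^\circ)$ acts on $\Lambda$ as $f$ does. Granting this, $f(f^\circ)^{-1}$ lies in $\I(\Sigma,P)$ and takes the first pair to the second.

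For a handle pair, $\Sigma^\circ$ has one boundary component in place of $c$. The homology of its planar capping is $\Span{x,y}^\perp \subset \Lambda$, and its boundary classes span $R$. For a pants pair, the neighborhood is a four-holed sphere, so $\widehat\Sigma$ is itself a capping of $\Sigma^\circ$ by planar surfaces. The boundary classes of $\Sigma^\circ$ then span $R \oplus \Span{x,y}$. In both cases the claim is Lemma \ref{lem:image} for $\Sigma^\circ$.
\end{proof}

\end{document}
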